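\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{condition}{Condition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}

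\begin{document}

\title{\bf Sharp Unique Continuation and Approximate Controllability for Stochastic Wave Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider wave equations with a nondegenerate Lipschitz multiplicative noise. We prove that a solution which vanishes almost surely on an arbitrarily small open set, at a single time, vanishes in the whole backward light cone of that set. This cone is optimal. The principal part is Lipschitz, the lower order terms in the drift are only bounded and adapted, and no convexity or analyticity is assumed. In particular, unique continuation holds across every timelike hypersurface, which is false for deterministic waves with smooth potentials. As an application, we show that the refined stochastic wave equation, with a diffusion control whose effect on the drift does not vanish, is approximately controllable from any nonempty open part $\Gamma_0$ of the boundary exactly when $T\ge\sup_x\dist(x,\Gamma_0)$. The proof changes the probability measure so that the noise becomes a large negative mass term, and then uses Carleman estimates whose weights have timelike gradients.
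\end{abstract}

\bigskip
\noindent{\bf 2020 Mathematics Subject Classification}. Primary 93B05, 35B60; Secondary 60H15, 93B07, 35L05.

\bigskip
\noindent{\bf Key Words}. Stochastic wave equations, unique continuation, approximate controllability, Carleman estimate, Girsanov transformation.

\section{Introduction}

Fix $T>0$, a connected open set $G\subset\R^d$ ($d\ge1$), and a bounded, Lipschitz, uniformly positive definite symmetric matrix function $a$ on $G$. Write $\cA z=\dv(a\nabla z)$. For $x,x'\in G$, let $\dist(x,x')$ be the infimum of $\int|a(\gamma)^{-1/2}\gamma'|$ over the $C^1$ curves $\gamma$ joining $x$ to $x'$ in $G$. This is the travel time of waves from $x$ to $x'$. We write $D_R=\{x\in\R^d:|x|<R\}$.

We work on a filtered probability space $(\Omega,\cF,\{\cF_t\}_{t\ge0},P)$ that satisfies the usual conditions and carries a one dimensional Brownian motion $B$. ``Adapted'' means progressively measurable. For a Banach space $H$, the spaces $L^2_\cF(0,T;H)$ and $L^\infty_\cF(0,T;H)$ consist of the adapted $H$-valued processes that are square integrable, respectively bounded, on $(0,T)\times\Omega$.

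Our first subject is the stochastic wave equation
\begin{equation}\label{wave}
\begin{cases}
dz=\hat z\,dt+b_1z\,dB,\\
d\hat z=(\cA z+F)\,dt+(b_2\hat z+b_3z)\,dB
\end{cases}
\qquad\text{in }(0,T)\times G.
\end{equation}
About the adapted random field $F$ we assume only that, for some constant $C_0$,
\begin{equation}\label{F}
|F|\le C_0\big(|z|+|\nabla z|+|\hat z|\big).
\end{equation}
For $b_1=0$, this is the classical equation $dz_t-\cA z\,dt=F\,dt+(b_2z_t+b_3z)\,dB$. The case $b_2=b_3=0$ arises in the control problem below.

\begin{definition}
A solution of \eqref{wave} is an adapted pair $(z,\hat z)$ whose paths are almost surely continuous from $[0,T]$ to $H^1_{\rm loc}(G)\times L^2_{\rm loc}(G)$, and which satisfies \eqref{F} and the two equations in \eqref{wave}, tested against functions in $C_0^\infty(G)$.
\end{definition}

No boundary condition is imposed. We make the following assumption on the noise.

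\begin{condition}\label{cond}
The fields $b_1,b_2,b_3$ are adapted and bounded. Moreover, one of the following holds almost surely, with nonrandom Lipschitz constants and a nonrandom $c_0>0$.
\begin{itemize}
\item[(A)] $b_1$ and $b_2$ are Lipschitz in $(t,x)$, and $|b_1-b_2|\ge c_0$.
\item[(B)] $b_1=b_2=0$, $b_3$ is Lipschitz in $(t,x)$, and $|b_3|\ge c_0$.
\end{itemize}
\end{condition}

The main result of this paper is the following.

\begin{theorem}\label{th uc}
Assume Condition \ref{cond}. Let $(z,\hat z)$ solve \eqref{wave}, and let $\cO\subset G$ be open and nonempty. If $z(T)=\hat z(T)=0$ in $\cO$ almost surely, then almost surely, for all $t\in[0,T]$,
$$
z(t)=\hat z(t)=0\quad\text{in }\{x\in G:\ \dist(x,\cO)<T-t\}.
$$
\end{theorem}

The first consequence is a local theorem of Holmgren type without analyticity.

\begin{corollary}\label{cor local}
Assume Condition \ref{cond}. Let $\phi$ be a $C^1$ function near $(t_0,x_0)\in(0,T)\times G$ such that $\phi=0$ and $\phi_t>-|a^{1/2}\nabla\phi|$ at this point. If a solution of \eqref{wave} vanishes almost surely in $\{\phi>0\}$ near $(t_0,x_0)$, then it vanishes almost surely in a neighborhood of $(t_0,x_0)$.
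\end{corollary}

This covers both sides of every timelike hypersurface, whatever its curvature, and the future side of every characteristic one. The second consequence shows that the cone in Theorem \ref{th uc} is optimal. Let $\supp(z,\hat z)(t)$ be the complement in $G$ of the largest open set on which $z(t)$ and $\hat z(t)$ vanish almost surely.

\begin{corollary}\label{cor supp}
Assume Condition \ref{cond}, and let $G$ be bounded with $C^2$ boundary. If a solution of \eqref{wave} has continuous paths in $H^1_0(G)\times L^2(G)$, then for all $t\in[0,T]$,
$$
\supp(z,\hat z)(t)=\big\{x\in G:\ \dist\big(x,\supp(z,\hat z)(0)\big)\le t\big\}.
$$
\end{corollary}

\begin{remark}
Because $F$ enters only through \eqref{F}, these results apply to the difference of two solutions of a semilinear equation with a Lipschitz nonlinearity in the drift. Thus the state on a small open set, at one sufficiently late time, determines the whole solution of the Dirichlet problem. Also, Theorem \ref{th uc} can be applied on subdomains, so it needs the bounds in \eqref{F} and Condition \ref{cond} only on compact subsets of $G$.
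\end{remark}

\begin{remark}
Some nondegeneracy is necessary. If $b_1=b_2=b$ is constant and $b_3=0$, then $e^{bB(t)-b^2t/2}(w,w_t)$ solves \eqref{wave} for every deterministic wave $w$, and a travelling wave violates the conclusion. The Lipschitz regularity of $a$ is optimal in the H\"older scale when $d\ge3$. Indeed, if $\cA w=0$, then $(e^{B(t)-t/2}w,0)$ solves \eqref{wave} with $b_1=1$ and $b_2=b_3=0$, and elliptic unique continuation fails for H\"older continuous $a$ of any exponent less than one \cite{Mandache}.
\end{remark}

We turn to controllability. For this part, $G$ is bounded with $C^2$ boundary $\Gamma$, $a\in C^3(\overline G)$, and $\{\cF_t\}$ is the augmented filtration of $B$. Let $\Gamma_0\subset\Gamma$ be nonempty and relatively open, let $0<\tau_0\le T$, and put $\Sigma_0=(T-\tau_0,T)\times\Gamma_0$. Consider the refined stochastic wave equation of L\"u and Zhang \cite{LZ19}:
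\begin{equation}\label{control}
\begin{cases}
dy=\hat y\,dt+(a_4y+v_1)\,dB&\text{in }(0,T)\times G,\\
d\hat y-\cA y\,dt=(a_1\cdot\nabla y+a_2y+a_5v_2)\,dt+(a_3y+v_2)\,dB&\text{in }(0,T)\times G,\\
y=1_{\Sigma_0}u&\text{on }(0,T)\times\Gamma,\\
(y,\hat y)(0)=(y_0,\hat y_0)\in L^2(G)\times H^{-1}(G).
\end{cases}
\end{equation}
The components of $a_1$ and the function $a_5$ belong to $L^\infty_\cF(0,T;W^{1,\infty}(G))$, and $a_2,a_3,a_4$ belong to $L^\infty_\cF(0,T;L^\infty(G))$. The controls are
$$
u\in L^2_\cF(0,T;L^2(\Gamma_0)),\qquad v_1\in L^2_\cF(0,T;L^2(G)),\qquad v_2\in L^2_\cF(0,T;H^{-1}(G)).
$$
The term $a_5v_2$ models the side effect of the diffusion control on the drift. In \cite{LZ19}, $a_5$ is taken to vanish on $\Gamma$. This is not needed to define solutions (see Subsection \ref{ss adj}), and we do not assume it.

\begin{definition}
System \eqref{control} is approximately controllable at time $T$ if, for each $(y_0,\hat y_0)$, the final states $(y,\hat y)(T)$ produced by all the controls are dense in $L^2(\Omega,\cF_T,P;L^2(G)\times H^{-1}(G))$.
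\end{definition}

Put $T_0=\sup_{x\in G}\dist(x,\Gamma_0)$.

\begin{theorem}\label{th app}
Assume that $a_5$ is Lipschitz in $(t,x)$ with a nonrandom constant, and that $|a_5|\ge c_0>0$. If $T\ge T_0$, then \eqref{control} is approximately controllable at time $T$, for every $\Gamma_0$ and every $\tau_0$.
\end{theorem}

The time is sharp.

\begin{theorem}\label{th neg}
If $T<T_0$, then \eqref{control} is not approximately controllable at time $T$, whatever the coefficients $a_1,\dots,a_5$.
\end{theorem}

For the deterministic wave equation the threshold is $2T_0$, and the control must act for that length of time (see \cite{LL}). In Theorem \ref{th app} the boundary control may act only during an arbitrarily short final interval.

The control structure in \eqref{control}, with a boundary control and controls in the diffusion, was used by L\"u \cite{Lu14} to prove exact controllability of stochastic transport equations. His proof rests on a Carleman estimate with the weight $|x|^2-c(t-T/2)^2$. The approach has since been developed for waves \cite{LZ19,LiaoLu,LLL} and for first order hyperbolic systems \cite{LLWY}; see also the book \cite{LZ21} and the reduction to samplewise problems in \cite{LW}. In these works on hyperbolic equations, the control region has to be large enough to support a suitable global weight. L\"u and Zhang \cite{LZ19} asked how such geometric restrictions could be weakened. For exact controllability some restriction is to be expected. For approximate controllability, one would like to use any open set, as one can for deterministic waves.

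The deterministic result comes from Holmgren's theorem and its extensions by Robbiano \cite{Robbiano}, Tataru \cite{Tataru} and others (see \cite{LL}). These require coefficients that are analytic in time, a property which is not available for It\^o equations. The requirement is essential. Alinhac and Baouendi \cite{AB} showed that smooth complex potentials can destroy unique continuation when pseudoconvexity fails. Recently Liao, L\"u and Zhang \cite{LLZ} constructed a real smooth potential and a nonzero wave that vanishes for all time on a set satisfying the geometric control condition.

For stochastic waves, uniqueness theorems based on Carleman estimates were obtained in \cite{Zhang,Lu13,LY}. The closest work to ours is that of L\"u and Liao \cite{LuLiao}, who discovered that nondegenerate noise can restore unique continuation. They proved it across hypersurfaces that may be characteristic, and obtained a global result for solutions vanishing in a cone. To our knowledge, no earlier result propagates vanishing from an arbitrary bounded open set, or identifies the exact region of uniqueness, in the presence of general bounded random lower order terms. Our method has two limitations: it needs Lipschitz noise coefficients, and we do not derive a stability estimate from it.

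The idea of the proof is as follows. Almost sure vanishing is preserved by an equivalent change of probability, so we may give $B$ any bounded drift, as in the support theorem of Stroock and Varadhan \cite{SV}. A large drift turns \eqref{wave}, locally, into a perturbation of
$$
w_{tt}-\Delta w=\lambda^2w,
$$
where $\lambda$ is at our disposal and the bound on $F$ does not depend on it. Low frequencies now grow like $e^{\lambda t}$, while high frequencies do not. The high frequency waves from which the deterministic counterexamples are built therefore become negligible. This lets us use Carleman weights with timelike gradients. The weight $(t+x_1)(t-x_1)^{1/4}$ then shows that the support of $w$ advances faster than any given speed $c<1$.

The weighted identity we use is of the classical kind \cite{Hormander}, in its It\^o form \cite{Zhang,Lu14}. Our lower bound for $w$ is a variant of the convexity argument of Agmon and Nirenberg \cite{AN}. The parabolic behavior of waves with a large damping term, which is related to our reduction, was used in control theory in \cite{LZZ}.

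Section 2 contains energy estimates, the duality for \eqref{control}, and the Carleman estimate. Theorem \ref{th uc} and its corollaries are proved in Section 3, Theorem \ref{th app} in Section 4, and Theorem \ref{th neg} in Section 5.

\section{Some preliminaries}

\subsection{Local energy estimates}

Consider the system
\begin{equation}\label{gen}
dw=(w_1+f_0)\,dt+\sigma\,dB,\qquad dw_1=(\cA w+f_1)\,dt+\sigma_1\,dB .
\end{equation}
Here $(w,w_1)$ has continuous paths in $H^1_{\rm loc}\times L^2_{\rm loc}$. The pairs $(f_0,f_1)$ and $(\sigma,\sigma_1)$ are adapted, take values in the same space, and are almost surely square integrable in time. For $\lambda\ge1$, put
$$
e_\lambda(w,w_1)=w_1^2+a\nabla w\cdot\nabla w+\lambda^2w^2 .
$$

\begin{lemma}\label{lm energy}
Assume that, for some constant $\Lambda$,
\begin{equation}\label{Lambda}
\big|2\lambda^2w(w_1+f_0)+2a\nabla w\cdot\nabla f_0+2w_1f_1\big|+e_\lambda(\sigma,\sigma_1)\le\Lambda\,e_\lambda(w,w_1).
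\end{equation}
Let $\chi(t,x)\ge0$ be a nonrandom Lipschitz function which vanishes for $x$ outside a compact subset of $G$, and put $E(t)=\int\chi\, e_\lambda(w,w_1)\,dx$. Then there is a bounded adapted process $\vartheta$ such that, with $\Theta(t)=\exp(\int_0^t\vartheta\,dB-\frac12\int_0^t\vartheta^2ds)$,
\begin{itemize}
\item[\rm(i)] $e^{-\Lambda t}E(t)/\Theta(t)$ is nonincreasing if $\chi_t\le-|a^{1/2}\nabla\chi|$;
\item[\rm(ii)] $e^{\Lambda t}E(t)/\Theta(t)$ is nondecreasing if $\chi_t\ge|a^{1/2}\nabla\chi|$.
\end{itemize}
The assumption on the support of $\chi$ can be dropped if $G$ is bounded with $C^2$ boundary and $H^1_{\rm loc}\times L^2_{\rm loc}$ is replaced by $H^1_0(G)\times L^2(G)$.
\end{lemma}

\begin{proof}
It\^o's formula and an integration by parts give $dE=\alpha\,dt+\beta\,dB$, where
\begin{align*}
\alpha&=\int\big[\chi_te_\lambda(w,w_1)-2w_1a\nabla w\cdot\nabla\chi\big]dx\\
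&\quad+\int\chi\big[2\lambda^2w(w_1+f_0)+2a\nabla w\cdot\nabla f_0+2w_1f_1+e_\lambda(\sigma,\sigma_1)\big]dx,\\
\beta&=2\int\chi\big[w_1\sigma_1+a\nabla w\cdot\nabla\sigma+\lambda^2w\sigma\big]dx .
\end{align*}
To justify this, mollify \eqref{gen} in $x$. Since $a$ is Lipschitz, Friedrichs' lemma shows that the commutator of $\cA$ with the mollifier, applied to a function in $H^1_{\rm loc}$, tends to zero in $L^2_{\rm loc}$. In the Dirichlet case, use the spectral projections of $\cA$ instead.

The first integral in $\alpha$ is nonpositive in case (i) and nonnegative in case (ii). The second is at most $\Lambda E$ in absolute value. Also $|\beta|\le2\sqrt\Lambda\,E$. Put $\vartheta=\beta/E$ where $E>0$, and $\vartheta=0$ elsewhere. Then $d(E/\Theta)=(\alpha/\Theta)\,dt$, and both claims follow.
\end{proof}

\subsection{The adjoint equation and duality}\label{ss adj}

In this subsection the assumptions made for \eqref{control} are in force. Put $\cH=H^1_0(G)\times L^2(G)$ and
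$$
\mathcal Lz=-a_1\cdot\nabla z+(a_2-\dv a_1-a_3a_5)z .
$$
The adjoint of \eqref{control} is the backward equation
\begin{equation}\label{adj}
\begin{cases}
dz=\hat z\,dt+(Z-a_5z)\,dB,\\
d\hat z=(\cA z+\mathcal Lz+a_3Z-a_4\widehat Z)\,dt+\widehat Z\,dB,\\
z|_\Gamma=0,\qquad(z,\hat z)(T)=(z_T,\hat z_T)\in L^2(\Omega,\cF_T,P;\cH).
\end{cases}
\end{equation}
Apart from the generator of the Dirichlet wave group, all its operators are bounded on $\cH$. Hence it has a unique solution, with $(z,\hat z)\in L^2(\Omega;C([0,T];\cH))$ adapted and $(Z,\widehat Z)\in L^2_\cF(0,T;\cH)$, and the solution depends continuously on the final datum \cite[Chapter 4]{LZ21}.

Write $\partial_\nu z=a\nabla z\cdot\nu$, where $\nu$ is the outward unit normal. For free Dirichlet waves, $\partial_\nu z$ is bounded in $L^2((0,T)\times\Gamma)$ by the $\cH$-norm of the data \cite{LLT}. Let $P_N$ be the spectral projections of $\cA$. The variation of constants formula and It\^o's isometry then show that $\partial_\nu P_Nz$ converges in $L^2_\cF(0,T;L^2(\Gamma))$. The limit $\partial_\nu z$ depends continuously on the final datum. If $\widehat Z=0$ and $F$ denotes the lower order drift, Green's formula for $P_Nz$ gives in the limit
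\begin{equation}\label{green}
d\int_G\hat z\,\phi\,dx=\Big[\int_G(F\phi-a\nabla z\cdot\nabla\phi)\,dx+\int_\Gamma\phi\,\partial_\nu z\,d\Gamma\Big]dt,\qquad\phi\in C^1(\overline G).
\end{equation}

As in \cite{LZ19}, solutions of \eqref{control} are defined by transposition. In particular, $(y,\hat y)(T)$ is the unique element of $L^2(\Omega,\cF_T,P;L^2(G)\times H^{-1}(G))$ such that every solution of \eqref{adj} satisfies
\begin{equation}\label{dual}
\begin{aligned}
&\E\big[\langle\hat y(T),z_T\rangle-\langle y(T),\hat z_T\rangle\big]-\langle\hat y_0,z(0)\rangle+\langle y_0,\hat z(0)\rangle\\
&\qquad=\E\int_0^T\big[\langle v_2,Z\rangle-\langle v_1,\widehat Z\rangle\big]dt-\E\int_{\Sigma_0}u\,\partial_\nu z\,d\Gamma dt .
\end{aligned}
\end{equation}

\begin{lemma}\label{lm dual}
System \eqref{control} is approximately controllable at time $T$ if and only if the following holds. If $(z,\hat z)\in L^2(\Omega;C([0,T];\cH))$ solves \eqref{wave} with
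\begin{equation}\label{coef}
b_1=-a_5,\qquad b_2=b_3=0,\qquad F=\mathcal Lz,
\end{equation}
and $\partial_\nu z=0$ on $\Sigma_0$ almost surely, then $(z,\hat z)=0$.
\end{lemma}

\begin{proof}
By linearity, take $(y_0,\hat y_0)=0$. By \eqref{dual}, a final datum annihilates all the reachable states exactly when $Z=\widehat Z=0$ and $\partial_\nu z=0$ on $\Sigma_0$. When $Z=\widehat Z=0$, equation \eqref{adj} is \eqref{wave} with \eqref{coef}. The claim follows from the Hahn--Banach theorem.
\end{proof}

\subsection{A Carleman estimate for waves with a large negative mass}

Let $\cQ=[0,T_1]\times D_{R_1}$, where $R_1=R+2T_1+2$ and $T_1,R>0$. In this subsection and in Subsection \ref{ss model}, $a$ is a matrix function on $D_{R_1}$.

\begin{definition}\label{def model}
Let $0<\eps\le1/2$ and $\lambda\ge1$. An $(\eps,\lambda)$-wave in $\cQ$ is an adapted pair $(w,w_1)$, defined on some filtered probability space and continuous in $H^1(D_{R_1})\times L^2(D_{R_1})$, such that
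\begin{equation}\label{model}
dw=w_1\,dt+\sigma\,dB,\qquad dw_1=(\cA w-2\lambda\mu w_1+\lambda^2mw+f)\,dt+\sigma_1\,dB .
\end{equation}
Here $\mu,m,f,\sigma,\sigma_1$ are adapted, the initial datum is square integrable, and almost surely
$$
\|a-I\|_{W^{1,\infty}(\cQ)}+\|\mu\|_{W^{1,\infty}(\cQ)}+\|m-1\|_{W^{1,\infty}(\cQ)}\le\eps,\qquad
f^2+e_\lambda(\sigma,\sigma_1)\le\eps^2e_\lambda(w,w_1).
$$
\end{definition}

We abbreviate $e_\lambda(w,w_1)$ to $e(w)$. For such a wave, \eqref{Lambda} holds with $\Lambda=(2+8\eps)\lambda$. Apply Lemma \ref{lm energy}(i) with $\chi$ a nonincreasing function of $|x|+2t$. This gives
\begin{equation}\label{upper}
\E\int_{D_R}e(w)(t)\,dx\le e^{2\lambda(1+4\eps)t}\,\E\int_{D_{R_1}}e(w)(0)\,dx,\qquad0\le t\le T_1 .
\end{equation}
Together with Doob's inequality for $\Theta$, conditionally on the initial time, it also gives
\begin{equation}\label{sup}
\E\sup_t\int_{D_R}e(w)(t)\,dx<\infty .
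\end{equation}

For $Y=(Y^0,Y')\in\R^{1+d}$, put $\langle Y,Y\rangle=(Y^0)^2-|Y'|^2$. For a function $\varphi(t,x)$, let $X_\varphi=(\varphi_t,-\nabla\varphi)$, and let $\varphi''$ be its Hessian in $(t,x)$.

\begin{definition}\label{def adm}
A function $\varphi$, smooth near a compact set $K\subset\R^{1+d}$, is admissible on $K$ if there is a constant $\ell>0$ such that, at each point of $K$,
\begin{itemize}
\item[(a)] $\varphi_t>|\nabla\varphi|$;
\item[(b)] $\varphi''(Y,Y)+\ell\langle Y,Y\rangle<0$ for every $Y\ne0$ with $d\varphi(Y)=0$;
\item[(c)] $\varphi''(X_\varphi,X_\varphi)<\ell\big(\langle X_\varphi,X_\varphi\rangle-1\big)$.
\end{itemize}
\end{definition}

Let $T_2\le T_1$, let $\varphi$ be admissible on $K\subset[0,T_2]\times D_R$, and let $\chi\in C^\infty([0,T_2]\times\R^d)$ be supported in $K$. Greek indices run from $0$ to $d$ and are summed when repeated, and $\partial_0=\partial_t$. Let $(g^{\alpha\beta})=\operatorname{diag}(1,-a)$. For an $(\eps,\lambda)$-wave, put
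\begin{gather*}
q=\chi e^{-\lambda\varphi}w,\qquad q_0=(\chi e^{-\lambda\varphi})_tw+\chi e^{-\lambda\varphi}w_1,\qquad q_j=\partial_jq\quad(1\le j\le d),\\
X^\alpha=g^{\alpha\beta}\partial_\beta\varphi+\mu\delta_0^\alpha,\qquad
n=g^{\alpha\beta}\partial_\alpha\varphi\,\partial_\beta\varphi+2\mu\varphi_t-m,\qquad
\psi=\tfrac12(\varphi_{tt}-\Delta\varphi)+\ell,\\
Mq=X^\alpha q_\alpha+\psi q,\qquad L=g^{\alpha\beta}q_\alpha q_\beta-\lambda^2nq^2,\qquad
J^\alpha=g^{\alpha\beta}q_\beta\,Mq-\tfrac12X^\alpha L .
\end{gather*}
Finally, let $\cE=1_{\supp d\chi}\,e^{-2\lambda\varphi}e(w)$, where $d\chi=(\chi_t,\nabla\chi)$.

\begin{proposition}\label{prop car}
There are positive constants $\eps_0,\lambda_0,c_1,C$, depending only on $\varphi,\ell,\chi$ and $K$, such that every $(\eps,\lambda)$-wave with $\eps\le\eps_0$ and $\lambda\ge\lambda_0$ satisfies, for $0\le t\le T_2$,
\begin{equation}\label{car}
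\E\int J^0(t)\,dx+c_1\E\int_0^t\!\!\int\chi^2e^{-2\lambda\varphi}e(w)\,dxds\le\E\int J^0(0)\,dx+C\,\E\int_0^t\!\!\int\cE\,dxds .
\end{equation}
Moreover, $|J^0|\le C1_Ke^{-2\lambda\varphi}e(w)$.
\end{proposition}

\begin{proof}
The last assertion is clear from the definitions. Write $e(q)=e_\lambda(q,q_0)$, and note that
\begin{equation}\label{equiv}
\chi^2e^{-2\lambda\varphi}e(w)\le C\big(e(q)+\cE\big).
\end{equation}
Conjugating \eqref{model}, we obtain
\begin{equation}\label{conj}
dq=q_0\,dt+\varsigma\,dB,\qquad dq_0=\big(\cA q-\lambda^2nq-2\lambda Mq+\tilde f\big)dt+\varsigma_0\,dB,
\end{equation}
where $\varsigma=\chi e^{-\lambda\varphi}\sigma$ and $\varsigma_0=(\chi e^{-\lambda\varphi})_t\sigma+\chi e^{-\lambda\varphi}\sigma_1$. The function $\tilde f$ is the sum of $\chi e^{-\lambda\varphi}f$, of $\lambda(2\psi-\varphi_{tt}+\cA\varphi)q$, and of terms containing derivatives of $\chi$. Hence
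\begin{equation}\label{errors}
\tilde f^2\le C\big(e(q)+\cE\big),\qquad e_\lambda(\varsigma,\varsigma_0)\le C\eps^2e(q)+C\cE .
\end{equation}

For a smooth function $q$ with $q_\alpha=\partial_\alpha q$, expanding $\partial_\alpha J^\alpha$ gives the identity
\begin{equation}\label{identity}
(q_{tt}-\cA q+\lambda^2nq)\,Mq=\partial_\alpha J^\alpha+\cR,
\end{equation}
where
\begin{align*}
\cR={}&-g^{\alpha\beta}(\partial_\alpha X^\gamma)q_\beta q_\gamma+\tfrac12X^\gamma(\partial_\gamma g^{\alpha\beta})q_\alpha q_\beta+\big(\tfrac12\partial_\alpha X^\alpha-\psi\big)L\\
&-\tfrac12\lambda^2X^\alpha(\partial_\alpha n)q^2-g^{\alpha\beta}(\partial_\alpha\psi)q_\beta\,q .
\end{align*}
Now $J^0$ is a quadratic form in $(q_0,\nabla q,\lambda q)$ with bounded adapted coefficients that are Lipschitz in $(t,x)$. For the solution of \eqref{conj}, It\^o's formula therefore gives the same terms as \eqref{identity}, together with a stochastic integral and a correction $I$. This correction is the same quadratic form evaluated at $(\varsigma_0,\nabla\varsigma,\lambda\varsigma)$, so $|I|\le Ce_\lambda(\varsigma,\varsigma_0)$. Integrating in $x$, we get
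\begin{equation}\label{ito}
\E\int J^0(t)\,dx-\E\int J^0(0)\,dx=\E\int_0^t\!\!\int\big[-2\lambda|Mq|^2-\cR+\tilde f\,Mq+I\big]dxds .
\end{equation}
This formula contains only first derivatives of $q$, and it is justified by mollifying \eqref{conj} in $x$ as in Lemma \ref{lm energy}. The stochastic integral has mean zero by \eqref{sup} and the Burkholder--Davis--Gundy inequality.

Put $Y=(q_0,-\nabla q)$. The functions $a-I$, $\mu$, $m-1$ and their first derivatives are bounded by $\eps$. Therefore
$$
Mq=d\varphi(Y)+O(\eps+\lambda^{-1})e(q)^{1/2},\qquad\cR=\cR_0+O(\eps+\lambda^{-1})e(q),
$$
where
$$
\cR_0=-\big[\varphi''(Y,Y)+\ell\langle Y,Y\rangle\big]+\lambda^2q^2\big[\ell\big(\langle X_\varphi,X_\varphi\rangle-1\big)-\varphi''(X_\varphi,X_\varphi)\big].
$$
By (b), (c) and compactness, there are $c_2,C_1>0$ such that $\cR_0+C_1d\varphi(Y)^2\ge3c_2e(q)$ on $K$. Hence $\cR+2C_1|Mq|^2\ge2c_2e(q)$ when $\eps$ is small and $\lambda$ is large. Also $\tilde f\,Mq\le\lambda|Mq|^2+\tilde f^2/(4\lambda)$. In view of \eqref{errors}, the integrand on the right of \eqref{ito} is at most $-c_2e(q)+C\cE$, after decreasing $\eps_0$ and increasing $\lambda_0$. With \eqref{equiv}, this proves \eqref{car}.
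\end{proof}

\section{Proof of Theorem \ref{th uc}}

\subsection{Waves with a large negative mass spread at full speed}\label{ss model}

\begin{proposition}\label{prop spread}
For each $c\in(0,1)$ there are $T_1,R_1,\rho,\eps>0$ with the following property. For every large $\lambda$, let $(w,w_1)$ be an $(\eps,\lambda)$-wave in $\cQ=[0,T_1]\times D_{R_1}$. The wave, its coefficients and its probability space may depend on $\lambda$. Assume that there are random functions $\kappa=\kappa_\lambda$ with $|\kappa-1|\le\eps$ such that
\begin{gather}
\limsup_{\lambda\to\infty}\E\Big(\|w(0)\|^2_{H^1(D_{R_1})}+\|w_1(0)-\lambda\kappa w(0)\|^2_{L^2(D_{R_1})}\Big)<\infty,\label{data1}\\
\liminf_{\lambda\to\infty}\E\|w(0)\|^2_{L^2(D_{\rho/2})}>0 .\label{data2}
\end{gather}
Then, for all sufficiently large $\lambda$, $w$ does not vanish almost surely in
$$
\cN=\big\{(t,x):\ \tfrac1{100}<t<T_1,\ |x|<R_1,\ x_1<-ct\big\}.
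$$
\end{proposition}

\begin{proof}
Write $x=(x_1,x')$, where $x'$ is absent if $d=1$. We first construct two weights. Then we derive a lower bound and an upper bound, which are incompatible if $w$ vanishes in $\cN$.

\medskip\noindent{\bf Step 1. The main weight.}
Fix $c'\in(c,1)$, and put $T_1=(2/(1-c'))^4$ and $s_\pm=t\pm x_1$. Let
$$
\varphi_0=s_+s_-^{1/4}\qquad\text{on}\qquad K_0=\big\{(t,x_1):\ \tfrac1{80}\le t\le T_1,\ -c't\le x_1\le t/2\big\}.
$$
Let $\partial_\pm$ denote the derivatives in the coordinates $(s_+,s_-)$. Both $\partial_+\varphi_0=s_-^{1/4}$ and $\partial_-\varphi_0=\frac14s_+s_-^{-3/4}$ are positive, so (a) in Definition \ref{def adm} holds. Put
$$
X_\pm=2(\partial_-\varphi_0)\partial_+\pm2(\partial_+\varphi_0)\partial_- .
$$
Then $X_+=X_{\varphi_0}$, and the kernel of $d\varphi_0$ is spanned by $X_-$ and the $x'$-directions. Since
$$
\partial_+^2\varphi_0=0,\qquad\partial_+\partial_-\varphi_0=\tfrac14s_-^{-3/4},\qquad\partial_-^2\varphi_0=-\tfrac3{16}s_+s_-^{-7/4},
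$$
we find
$$
\varphi_0''(X_\pm,X_\pm)=\big(\pm\tfrac12-\tfrac34\big)s_+s_-^{-5/4}<0 .
$$
Thus $\varphi_0''\le0$ on the kernel of $d\varphi_0$. On this kernel $\langle Y,Y\rangle$ is negative definite, by (a). So (b) holds for every $\ell>0$, and (c) holds for small $\ell>0$.

For $\delta>0$, define
$$
\varphi=\varphi_0+\tfrac1{20}+\delta|x'|^2,\qquad K=\big\{(t,x):\ (t,x_1)\in K_0,\ \delta|x'|^2\le T_1\big\}.
$$
On $K$, the first and second derivatives of $\varphi$ differ from those of $\varphi_0$ by $O(\sqrt\delta)$, and the latter range over a compact set independent of $\delta$. Hence we can fix $\delta$ so that $\varphi$ is admissible on $K$. Fix $R>1$ with $K\subset[0,T_1]\times D_R$, and put $R_1=R+2T_1+2$.

We claim that
\begin{equation}\label{bdry}
\varphi\ge t+\tfrac1{100}\qquad\text{on }\partial K\setminus\{x_1=-c't\}.
\end{equation}
This is clear where $t=1/80$ and where $\delta|x'|^2=T_1$. For the other two faces, write $\varphi_0=t^{5/4}\Phi(x_1/t)$ with $\Phi(y)=(1+y)(1-y)^{1/4}$. We have $\Phi\ge1-c'$ on $[-c',1/2]$, so $\varphi\ge2T_1$ where $t=T_1$. Where $x_1=t/2$, we use $\Phi(1/2)>5/4$ and
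$$
\max_{t>0}\big(t-\tfrac54t^{5/4}\big)=\tfrac15\big(\tfrac{16}{25}\big)^4<0.034 .
$$
This proves \eqref{bdry}. On the other hand, at $t_*=(4/5)^4$,
$$
\varphi(t_*,0)-t_*=\tfrac1{20}-\tfrac15\big(\tfrac45\big)^4<-\tfrac1{40}.
$$

We can therefore choose $\chi\in C_0^\infty(\operatorname{int}K)$ and $\rho\in(0,1/4)$ such that
\begin{gather}
\supp d\chi\subset\cN\cup\big\{\varphi\ge t+\tfrac1{200}\big\},\label{chi1}\\
\chi=1\quad\text{and}\quad\varphi\le t-\tfrac1{40}\qquad\text{on }[t_*-\rho,t_*+\rho]\times D_{2\rho}.\label{chi2}
\end{gather}

\medskip\noindent{\bf Step 2. A second weight.}
Fix a smooth function $k(x)\ge0$ with $k=0$ in $D_{\rho/2}$ and $k=3$ outside $D_\rho$. For $0<\eta<1/100$, put
$$
\tilde\varphi=t+\eta\big(k(x)-t-\tfrac12t^2\big)\qquad\text{on }\widetilde K=[0,1]\times\overline{D_{2\rho}} .
$$
Then $X_{\tilde\varphi}=(1,0)+O(\eta)$ and
$$
\tilde\varphi''(Y,Y)=\eta\big[-(Y^0)^2+\nabla^2k(Y',Y')\big].
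$$
Take $\ell=\eta(1+\max|\nabla^2k|)$. If $d\tilde\varphi(Y)=0$, then $|Y^0|\le C\eta|Y'|$, so (b) holds for small $\eta$. In (c), the left side is $-\eta+O(\eta^2)$ and the right side is $O(\eta^2)$. Hence $\tilde\varphi$ is admissible on $\widetilde K$ for small $\eta$. Also,
\begin{equation}\label{tilde}
\tilde\varphi\ge t-2\eta\quad\text{on }\widetilde K,\qquad\tilde\varphi\ge t+\eta\quad\text{where }|x|\ge\rho .
\end{equation}
Below we fix $\eta$ small, and then $\eps$ small. Both choices depend only on $c$.

\medskip\noindent{\bf Step 3. The lower bound.}
By \eqref{data1} and \eqref{upper},
\begin{equation}\label{upper2}
\E\int_{D_R}e(w)(t)\,dx\le C\lambda^2e^{2\lambda(1+4\eps)t},\qquad0\le t\le T_1 .
\end{equation}
Apply Proposition \ref{prop car} with $T_2=1$, the weight $\tilde\varphi$, and a cutoff $\tilde\chi\in C_0^\infty(D_{2\rho})$ equal to $1$ on $D_\rho$. By \eqref{tilde} and \eqref{upper2}, the last term in \eqref{car} is at most $C\lambda^2e^{-2\lambda\eta+8\lambda\eps}$. This tends to zero if $4\eps<\eta$.

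At $t=0$ we have $q=\tilde\chi e^{-\lambda\eta k}w(0)$. By \eqref{data1},
$$
(q_0,\nabla q)=\lambda q\,\big(\kappa-1+\eta,\,-\eta\nabla k\big)+r_\lambda,
$$
where $r_\lambda$ is bounded in $L^2(\Omega\times\R^d)$ uniformly in $\lambda$. Also, at $t=0$,
$$
X^0=1-\eta+O(\eps),\qquad n=-2\eta+O(\eta^2+\eps).
$$
Inserting these expressions in $J^0=q_0\,Mq-\frac12X^0L$ gives
$$
\E\int J^0(0)\,dx=\lambda^2\,\E\int\big[-\eta+O(\eta^2+\eps)\big]q^2\,dx+O(\lambda).
$$
The constant in $O(\eta^2+\eps)$ depends only on $k$. We choose $\eta$ and $\eps$ so that the bracket is at most $-\eta/2$. Since $q=w(0)$ in $D_{\rho/2}$, condition \eqref{data2} and inequality \eqref{car} yield
$$
\E\int J^0(t)\,dx\le-c_3\lambda^2,\qquad0\le t\le1,
$$
for some $c_3>0$ and all large $\lambda$. The bound on $|J^0|$ in Proposition \ref{prop car} and \eqref{tilde} now give, for large $\lambda$,
\begin{equation}\label{lower}
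\E\int_{D_{2\rho}}e(w)(t)\,dx\ge e^{2\lambda(t-2\eta)},\qquad0\le t\le1 .
\end{equation}

\medskip\noindent{\bf Step 4. The contradiction.}
Suppose that $w=0$ in $\cN$ almost surely, for arbitrarily large $\lambda$. The first equation in \eqref{model} shows that $w_1=0$ there too, so $e(w)=0$ in $\cN$. Apply Proposition \ref{prop car} with $\varphi$, $\chi$ and $t=T_2=T_1$. Both terms containing $J^0$ vanish. By \eqref{chi1} and \eqref{upper2},
$$
\E\int_0^{T_1}\!\!\int\chi^2e^{-2\lambda\varphi}e(w)\,dxdt\le C\lambda^2\exp\Big(-\frac\lambda{100}+8\eps T_1\lambda\Big).
$$
The right side tends to zero if $8\eps T_1<1/100$. By \eqref{chi2} and \eqref{lower}, the left side is at least $2\rho\exp\big(2\lambda(\frac1{40}-2\eta)\big)$, which tends to infinity. This contradiction completes the proof.
\end{proof}

\subsection{The change of probability}

We return to a solution $(z,\hat z)$ of \eqref{wave} under Condition \ref{cond}. Let $S(t)$ be the complement in $G$ of the largest open set on which $z(t)$ vanishes almost surely. The next result says that $S(t)$ advances at almost unit speed in any prescribed direction.

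\begin{proposition}\label{prop step}
Let $G'\subset G$ be compact and let $c\in(0,1)$. There are $N,r_0>0$ with the following property. Let $0<r\le r_0$, $0\le t_0\le T-Nr$ and $x_0\in S(t_0)\cap G'$, and let $\xi$ be a unit vector. Then there are $t$ and $x\in S(t)$ such that
\begin{equation}\label{step}
\frac r{100}\le t-t_0\le Nr,\qquad|x-x_0|\le Nr,\qquad\xi\cdot a(x_0)^{-1/2}(x-x_0)\ge c(t-t_0).
\end{equation}
\end{proposition}

\begin{proof}
Fix $\bar c\in(c,1)$, and let $T_1,R_1,\rho,\eps$ be given by Proposition \ref{prop spread} for $\bar c$. Choose an orthogonal matrix $O$ whose first column is $-\xi$. Introduce the variables $(s,y)\in\cQ'=[0,T_1+1]\times D_{R_1+2}$ by
$$
t=t_0+rs,\qquad x=x_0+r\,a(x_0)^{1/2}Oy .
$$
Choose $N$ so that $t-t_0\le Nr$ and $|x-x_0|\le Nr$ on $\cQ'$. For small $r$, these points $x$ lie in a fixed compact subset of $G$. Put
$$
\zeta=z,\qquad\hat\zeta=r\hat z,\qquad\widetilde B(s)=r^{-1/2}\big(B(t_0+rs)-B(t_0)\big).
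$$
Then
\begin{equation}\label{scaled}
\begin{cases}
d\zeta=\hat\zeta\,ds+r^{1/2}b_1\zeta\,d\widetilde B,\\
d\hat\zeta=(\widetilde\cA\zeta+\widetilde F)\,ds+(r^{1/2}b_2\hat\zeta+r^{3/2}b_3\zeta)\,d\widetilde B .
\end{cases}
\end{equation}
Here $\widetilde\cA=\dv(\tilde a\nabla\,\cdot)$ with $\|\tilde a-I\|_{W^{1,\infty}}\le Cr$, and $|\widetilde F|\le Cr(|\zeta|+|\nabla\zeta|+|\hat\zeta|)$. The constants $C$ in these and the following bounds on coefficients do not depend on $t_0,x_0,\xi,r$ or $\lambda$.

Suppose that no point satisfies \eqref{step}. Then, almost surely,
\begin{equation}\label{vanish}
\zeta=0\qquad\text{in }\cQ'\cap\big\{s>\tfrac1{100},\ y_1<-cs\big\}.
\end{equation}
Since $x_0\in S(t_0)$, there is an event in $\cF_{t_0}$ of positive probability on which $\zeta(0)\ne0$ in $L^2(D_{\rho/2})$ and the norm of $(\zeta,\hat\zeta)(0)$ in $H^1(D_{R_1+2})\times L^2(D_{R_1+2})$ is bounded. We multiply the solution by the indicator of this event. This preserves \eqref{scaled} and \eqref{vanish}.

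Let $h$ be a bounded adapted process. By Girsanov's theorem, there is a probability $Q$, equivalent to $P$ and equal to it on $\cF_{t_0}$, under which
$$
W(s)=\widetilde B(s)-\int_0^sh\,ds'
$$
is a Brownian motion on $[0,T_1+1]$. Property \eqref{vanish} holds $Q$-almost surely as well. For each large $\lambda$ we shall choose $h$ so as to produce an $(\eps,\lambda)$-wave under $Q$. A superscript $0$ on $b_i$ denotes its value at $(t_0,x_0)$, which is $\cF_{t_0}$-measurable.

\medskip\noindent{\bf Case (A).}
Put $\beta=b_1^0-b_2^0$ and
$$
h=\frac{2\lambda}{r^{1/2}\beta},\qquad\gamma_0=\frac{b_1^0+b_2^0}\beta,\qquad p_i=\frac{2b_i}\beta-\gamma_0\quad(i=1,2).
$$
Then $p_1-1$ and $p_2+1$ are $O(r)$ in $W^{1,\infty}(\cQ')$. Let $(w,\hat w)=e^{-\lambda\gamma_0s}(\zeta,\hat\zeta)$. By \eqref{scaled},
\begin{align*}
dw&=(\hat w+\lambda p_1w)\,ds+r^{1/2}b_1w\,dW,\\
d\hat w&=\Big(\widetilde\cA w+\lambda p_2\hat w+\frac{2\lambda rb_3}\beta w+e^{-\lambda\gamma_0s}\widetilde F\Big)ds+(r^{1/2}b_2\hat w+r^{3/2}b_3w)\,dW .
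\end{align*}
Put $w_1=\hat w+\lambda p_1w$. Then $(w,w_1)$ satisfies \eqref{model}, with $\widetilde\cA$ and $W$ in place of $\cA$ and $B$, and with
\begin{gather*}
\mu=-\tfrac12(p_1+p_2),\qquad m=-p_1p_2,\qquad f=\lambda(\partial_sp_1)w+\frac{2\lambda rb_3}\beta w+e^{-\lambda\gamma_0s}\widetilde F,\\
\sigma=r^{1/2}b_1w,\qquad\sigma_1=r^{1/2}b_2\hat w+r^{3/2}b_3w+\lambda p_1\sigma .
\end{gather*}
Since $\hat w^2\le Ce(w)$, this is a $(Cr^{1/2},\lambda)$-wave, and hence an $(\eps,\lambda)$-wave if $r_0$ is small. Take $\kappa=p_1(0,\cdot)$. Then $w(0)=\zeta(0)$ and $w_1(0)-\lambda\kappa w(0)=\hat\zeta(0)$, so \eqref{data1} and \eqref{data2} hold. By \eqref{vanish}, $w=0$ in the set $\cN$ associated with $\bar c$. This contradicts Proposition \ref{prop spread}.

\medskip\noindent{\bf Case (B).}
Here a short initial pulse is needed to prepare the data. Put $m=b_3/b_3^0$, so that $m-1=O(r)$ in $W^{1,\infty}(\cQ')$. Let $\tau=\lambda^{-2}$ and
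$$
h=\frac\lambda{\tau r^{3/2}b_3^0}\quad\text{on }[0,\tau),\qquad h=\frac{\lambda^2}{r^{3/2}b_3^0}\quad\text{on }[\tau,T_1+1].
$$
On $[0,\tau]$, put $\tilde\zeta=\hat\zeta-\lambda(s/\tau)m\zeta$. The large term $\lambda\tau^{-1}m\zeta$ in the drift cancels, and we get
\begin{align*}
d\zeta&=\Big(\tilde\zeta+\lambda\frac s\tau m\zeta\Big)ds,\\
d\tilde\zeta&=\Big(\widetilde\cA\zeta+\widetilde F-\lambda\frac s\tau\big((\partial_sm)\zeta+m\hat\zeta\big)\Big)ds+r^{3/2}b_3\zeta\,dW .
\end{align*}
This system satisfies \eqref{Lambda} for the energy density $e_1$, with $\Lambda=C\lambda^2$. Since $\Lambda\tau=C$, Lemma \ref{lm energy}(i) shows that
$$
\sup_{s\le\tau}\E_Q\Big(\|\zeta(s)\|^2_{H^1(D_{R_1})}+\|\tilde\zeta(s)\|^2_{L^2(D_{R_1})}\Big)
$$
is bounded uniformly in $\lambda$. The first equation then gives
$$
\E_Q\|\zeta(\tau)-\zeta(0)\|^2_{L^2(D_{R_1})}=O(\lambda^2\tau^2)\longrightarrow0 .
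$$

Now put $(w,w_1)(s)=(\zeta,\hat\zeta)(\tau+s)$. For small $r_0$, this is an $(\eps,\lambda)$-wave with $\mu=0$, $\sigma=0$, and mass coefficient $m(\tau+\cdot,\cdot)$. With $\kappa=m(\tau,\cdot)$, we have $w_1(0)-\lambda\kappa w(0)=\tilde\zeta(\tau)$. Hence \eqref{data1} and \eqref{data2} hold. When $\tau\le(\bar c-c)/100$, property \eqref{vanish} implies that $w=0$ in the set $\cN$ associated with $\bar c$. Again this contradicts Proposition \ref{prop spread}.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{th uc}]
Let $x_*\in\cO$. The solution satisfies \eqref{Lambda} with $\lambda=1$ and some constant $\Lambda$. Apply Lemma \ref{lm energy}(ii) with $\chi$ a nonincreasing function of $|x-x_*|+C(T-t)$, supported in a small ball around $x_*$, where $C$ is large. Since $E(T)=0$, we find that $z$ vanishes almost surely in a neighborhood of $(T,x_*)$ in $[0,T]\times G$.

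Suppose that $x_0\in S(t_0)$ and $\dist(x_0,x_*)<T-t_0$. Choose a $C^1$ curve $\gamma:[t_0,T]\to G$ from $x_0$ to $x_*$ with $|a(\gamma)^{-1/2}\gamma'|\le c_4<1$. Fix $c\in(c_4,1)$ and a compact neighborhood $G'\subset G$ of the curve. Put $\Psi(t,x)=|x-\gamma(t)|$. If $\delta>0$ is small, then $\Psi\le\delta$ implies $x\in G'$, and
\begin{equation}\label{tube}
\Psi_t\le c_4\big|a(\gamma(t))^{1/2}\nabla\Psi\big|\le\frac{c+c_4}2\big|a(x)^{1/2}\nabla\Psi\big|\qquad\text{where }0<\Psi\le\delta .
\end{equation}

Let $x\in S(t)$, with $\Psi(t,x)\le\delta$ and $t_0\le t\le T-Nr$. We claim that, if $r$ is small in terms of $\delta$, Proposition \ref{prop step} provides a point $\bar x\in S(\bar t\,)$ with $r/100\le\bar t-t\le Nr$ and $\Psi(\bar t,\bar x)\le\delta$. If $\Psi(t,x)\le\delta/2$, any $\xi$ will do, because $\Psi$ changes by $O(r)$. Otherwise, take
$$
\xi=-\frac{a(x)^{1/2}\nabla\Psi}{|a(x)^{1/2}\nabla\Psi|}.
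$$
By \eqref{step}, \eqref{tube} and Taylor's formula,
$$
\Psi(\bar t,\bar x)-\Psi(t,x)\le-\frac{c-c_4}2\big|a(x)^{1/2}\nabla\Psi\big|\,\frac r{100}+o(r),
$$
uniformly on $\{\delta/2\le\Psi\le\delta\}$. Since $|\nabla\Psi|=1$, the right side is negative for small $r$. This proves the claim.

Starting from $(t_0,x_0)$, after finitely many steps we reach a point $x\in S(t)$ with $T-Nr<t\le T$ and $|x-\gamma(t)|\le\delta$. For small $\delta$ and $r$, this point lies in the neighborhood of $(T,x_*)$ where $z$ vanishes, which is a contradiction.

Hence, for each $t$, $z(t)=0$ almost surely in $\{\dist(x,\cO)<T-t\}$. By continuity of the paths, this holds almost surely for all $t$ at once. The first equation in \eqref{wave} and the continuity of $\hat z$ give the same conclusion for $\hat z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor local}]
There is $\xi\in\R^d$ with $|a(x_0)^{-1/2}\xi|<1$ and $\phi_t+\xi\cdot\nabla\phi>0$ at $(t_0,x_0)$. For small $s>0$, the solution vanishes near $(t_0+s,x_0+s\xi)$, and $\dist(x_0,x_0+s\xi)<s$. Apply Theorem \ref{th uc} with $t_0+s$ in place of $T$.
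\end{proof}

\begin{proof}[Proof of Corollary \ref{cor supp}]
Let $K=\supp(z,\hat z)(0)$. If $K$ is empty, Lemma \ref{lm energy}(i) with $\chi=1$ shows that the solution is zero. Otherwise, the same lemma with $\chi=(\dist(x,K)-t)_+$ shows that
\begin{equation}\label{speed}
z(t)=\hat z(t)=0\qquad\text{in }\{x\in G:\ \dist(x,K)>t\}.
\end{equation}
Conversely, suppose that $t>0$ and that $(z,\hat z)(t)$ vanishes almost surely in a neighborhood $\cO$ of $x$. Theorem \ref{th uc} on $[0,t]$ gives $\dist(K,\cO)\ge t$. Since $\cO$ contains a ball around $x$, it follows that $\dist(x,K)>t$.
\end{proof}

\section{Proof of Theorem \ref{th app}}

Let $(z,\hat z)$ be as in Lemma \ref{lm dual}, with $\partial_\nu z=0$ on $\Sigma_0$. By \eqref{coef} and the assumptions on $a_5$, inequality \eqref{F} and Condition \ref{cond}(A) hold. We must show that the solution is zero.

Let $x\in G$ satisfy $\dist(x,\Gamma_0)<T$. Choose $\bar x\in\Gamma_0$ and $\tau\in(0,\tau_0)$ with $\dist(x,\bar x)<T-\tau$. Let $\mathcal D$ be a small ball centered at $\bar x$ such that $\mathcal D\cap\Gamma\subset\Gamma_0$, and put $\widetilde G=G\cup\mathcal D$. Extend $a$ and $a_5$ to $\widetilde G$ by composing them with the nearest point projection onto $\overline G$. This projection is Lipschitz near $\overline G$, so the extensions satisfy the same hypotheses. Extend $z$, $\hat z$ and $F$ by zero.

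Since $z=\partial_\nu z=0$ on $\Sigma_0$, formula \eqref{green} shows that the extended pair solves \eqref{wave} in $(T-\tau,T)\times\widetilde G$. At time $T$ it vanishes in the open set $\mathcal D\setminus\overline G$, whose closure contains $\bar x$. By Theorem \ref{th uc} in $\widetilde G$, the pair $(z,\hat z)(T-\tau)$ vanishes almost surely in a neighborhood of $\bar x$. Let $\cO$ be the intersection of this neighborhood with $G$. Then $\dist(x,\cO)<T-\tau$. A second application of Theorem \ref{th uc}, now in $(0,T-\tau)\times G$, shows that $(z,\hat z)(0)$ vanishes near $x$.

Thus $(z,\hat z)(0)=0$ in $\{\dist(\cdot,\Gamma_0)<T\}$. Since $T\ge T_0$, the complement of this set in $G$ is empty or is a level set of $\dist(\cdot,\Gamma_0)$. Such a level set has measure zero. Indeed, the gradient of a Lipschitz function vanishes almost everywhere on each level set, whereas $|a^{1/2}\nabla\dist(\cdot,\Gamma_0)|=1$ almost everywhere in $G$.

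Hence $(z,\hat z)(0)=0$. Lemma \ref{lm energy}(i) with $\chi=1$ gives $(z,\hat z)=0$, and Lemma \ref{lm dual} completes the proof.\qed

\section{Proof of the lack of approximate controllability}

\begin{proof}[Proof of Theorem \ref{th neg}]
Since $T<T_0$, there is $\delta>0$ such that the open set $\{x\in G:\dist(x,\Gamma_0)>T+\delta\}$ is nonempty. Take a nonzero smooth initial datum whose support $K$ is a compact subset of this set. Let $(z,\hat z)\in L^2(\Omega;C([0,T];\cH))$ be the corresponding solution of the linear Dirichlet problem \eqref{wave}, \eqref{coef}.

The proof of \eqref{speed} uses only Lemma \ref{lm energy}, so it applies to all the coefficients allowed in \eqref{control}. It shows that $(z,\hat z)$ vanishes in $[0,T]\times\{\dist(\cdot,\Gamma_0)<\delta\}$. Using \eqref{green} with test functions supported near points of $\Gamma_0$, we get $\partial_\nu z=0$ on $(0,T)\times\Gamma_0$. The solution is not zero, so by Lemma \ref{lm dual} the system is not approximately controllable at time $T$.
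\end{proof}

\end{document}
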